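# Permutation inference for average treatment effects with arbitrarily many outcomes

Claude

*Autonomous unpublished manuscript*

**Abstract.** With many outcomes, investigators often choose a composite outcome from the data and account for the choice by permuting the treatment labels. This practice is justified under Fisher's hypothesis of no effect on any unit. We show that, with equal arms, it also gives valid inference for Neyman's sample average effects under arbitrary effect heterogeneity. First, in every norm and for every number $L$ of outcomes, the permutation quantile is a finite-sample confidence radius after a second-order enlargement. The enlargement involves only the quantile, the range of the outcomes and the sample size $n$, and its order is optimal. Second, for bounded, nondegenerate and arbitrarily dependent outcomes, the unmodified permutation test based on the largest $t$-statistic asymptotically controls the familywise error rate when $\log L=o(n^{1/2})$. This range is sharp, and it extends past the limit $n^{1/3}$ of Gaussian approximation. Third, the test based on unrestricted inverse regression can fail once $L$ exceeds $n^{2/3}$. The proofs replace the multivariate central limit theorem by a dimension-free Brunn–Minkowski inequality for sums of vectors with random signs.

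## 1. Introduction

Randomized trials and field experiments often record many outcomes and summarize them by a composite with data-driven weights. Zhang, Li and Ding (2025) proposed to obtain the weights by regressing the treatment on the outcomes, and showed that these weights maximize the standardized effect size. Their theory holds the number $L$ of outcomes fixed, and they left open the case of rare outcomes with $L$ proportional to the sample size $n$. For large $L$, the usual remedy is to permute the treatment labels. This is done for inverse regression statistics (Ludwig et al., 2017; Bind and Rubin, 2023) and for the largest $t$-statistic (Westfall and Young, 1993; Anderson, 2008). Permutation accounts for both the search over weights and the dependence among outcomes. However, it rests on Fisher's sharp null hypothesis, whereas the scientific question usually concerns Neyman's average effects.

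For fixed $L$ and equal arms, three facts reconcile the two: a central limit theorem (Li and Ding, 2017), Neyman's covariance inequality, and the inequality of Anderson (1955) for Gaussian measures. See Ding (2017), Wu and Ding (2021) and Cohen and Fogarty (2022). The first fact restricts the dimension. Chernozhukov et al. (2026) showed that the error of Gaussian approximation over rectangles can be of order $\{(\log L)^3/n\}^{1/2}$, even for bounded, symmetric, independent summands. For a general norm, no Gaussian approximation need hold.

Finite-sample results cover special cases. Sudijono et al. (2026) proved that Fisher's test is valid under Neyman's null in balanced experiments with one binary outcome, and raised the problem of bounded outcomes. Freidling (2026) gave intervals for a scalar effect based on concentration inequalities. In high dimensions, Arlot et al. (2010) justified resampled quantiles for observations that are symmetric about a common mean, which excludes heterogeneous fixed effects. Tolstikhin et al. (2015) compared sampling without replacement with permutation in any norm, but at the level of expectations.

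We advance this literature in three directions. First, we prove that the permutation distribution is more dispersed than the true distribution of the estimation error, up to a second-order margin, in every norm and every dimension. This gives confidence intervals for the effects on all composite outcomes simultaneously, with no condition on the complexity of the set of weights. Second, we find the sharp dimension range in which the permutation test based on the largest standardized effect is valid without any margin. For rare binary outcomes, it suffices that each outcome has many more than $(\log L)^2$ events. Third, we show that the unrestricted inverse regression test does not share this robustness when $L$ is proportional to $n$.

Our main tool is an approximate log-concavity property of sums of vectors with random signs. Its proof starts from the entropy of random midpoints on the discrete cube (Ollivier and Villani, 2012) and from coordinate-by-coordinate couplings (Gozlan et al., 2014), in the spirit of the stochastic proofs of Lehec (2013). The new step bounds the distance between the random midpoint and the arithmetic midpoint in an arbitrary norm.

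## 2. Completely randomized experiments with arbitrarily many outcomes

### 2.1 Notation: potential outcomes, composite outcomes and permutation distribution

Consider $n$ units with fixed potential outcomes $Y_i(1),Y_i(0)\in\mathbb R^L$. A uniformly chosen half of the units receive the treatment. Let $s_i=1$ for treated units and $s_i=-1$ for control units. Define

$$a_i=\{Y_i(1)+Y_i(0)\}/2,\qquad d_i=\{Y_i(1)-Y_i(0)\}/2,\qquad \bar a=n^{-1}\sum_i a_i ,$$

so that the observed outcome is $Y_i=a_i+s_id_i$. The average treatment effect is $\tau=2n^{-1}\sum_i d_i$, and the difference in means is $\hat\tau=2n^{-1}\sum_i s_iY_i$. Let $s^*$ be an independent copy of $s$, and let $\hat\tau^*=2n^{-1}\sum_i s_i^*Y_i$. Then

$$\hat\tau-\tau=\frac2n\sum_i s_ia_i,\qquad \hat\tau^*=\frac2n\sum_i s_i^*a_i+\frac2n\sum_i s_i^*s_id_i .\tag{1}$$

Write $\mathrm{pr}^*$ and $E^*$ for probability and expectation given $s$. The law of $\hat\tau^*$ under $\mathrm{pr}^*$ is the permutation distribution.

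Let $\mathcal B\subset\mathbb R^L$ be a prespecified compact set of weights. The largest estimation error over the composite outcomes $b^{\mathsf T}Y$ is $\|\hat\tau-\tau\|$, where

$$\|v\|=\max_{b\in\mathcal B}|b^{\mathsf T}v| .$$

Every seminorm has this form. Let $q_\alpha$ be the smallest $t$ with $\mathrm{pr}^*(\|\hat\tau^*\|\le t)\ge1-\alpha$. Fisher's test rejects at level $\alpha$ when $\|\hat\tau\|>q_\alpha$.

For $A\subset\mathbb R^L$, let $A^x$ be the set of points whose distance from $A$ in $\|\cdot\|$ is at most $x$. Throughout, $\epsilon_1,\epsilon_2,\ldots$ are independent fair signs, $C$ and $c$ are positive universal constants, $\delta\in(0,1)$, and $\gamma=\delta^{-1}\log(2/\delta)$.

### 2.2 Comparison between the permutation and sampling distributions

By (1), $\hat\tau^*$ is a copy of $\hat\tau-\tau$ plus a symmetric perturbation. In a Gaussian model, such a perturbation can only lower the probability of a symmetric convex set. We first establish a substitute for this property. For a sequence $v=(v_1,\ldots,v_m)$ of vectors, define

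$$M(v)=\max_j\|v_j\|,\qquad W(v)=E\Big\|\sum_j\epsilon_jv_j\Big\|,\qquad \sigma(v)^2=\max_{b\in\mathcal B}\sum_j(b^{\mathsf T}v_j)^2 .$$

Let $\Delta(v)=4\{M(v)W(v)\}^{1/2}$. If $\mathcal B$ has $N<\infty$ elements, let $\Delta(v)$ instead be the smaller of this number and $M(v)\{2\log(2N)\}^{1/2}+\{M(v)\sigma(v)\}^{1/2}$.

**Proposition 1.** *Let $S=\sum_j\epsilon_jv_j$ and $x=6\gamma\Delta(v)$. For all convex sets $A_0,A_1\subset\mathbb R^L$,*

$$\{\mathrm{pr}(S\in A_0)\,\mathrm{pr}(S\in A_1)\}^{1/2}\le\mathrm{pr}\{S\in(A_0/2+A_1/2)^x\}+\delta .$$

For a log-concave law, this inequality holds with $x=\delta=0$. For fixed $\delta$, the enlargement $x$ is negligible relative to $E\|S\|$ as soon as each summand is. The dimension plays no role.

Let $\Delta=\Delta(a_1-\bar a,\ldots,a_n-\bar a)+\Delta(d_1,\ldots,d_n)$.

**Proposition 2.** *Let $A=-A$ be a convex set, and let $x=C\gamma\Delta/n$.*

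*(i) (Average version) We have $\mathrm{pr}(\hat\tau^*\in A)\le\mathrm{pr}(\hat\tau-\tau\in A^x)+\delta$.*

*(ii) (Conditional version) With probability at least $1-\delta$, we have $\mathrm{pr}^*(\hat\tau^*\in A)\le\mathrm{pr}(\hat\tau^*\in A^x)+\delta$.*

Together, the two parts extend Neyman's inequality from covariance matrices to entire distributions. Neither part assumes a null hypothesis.

### 2.3 Finite-sample inference for the composite outcomes

Let $B=\max_{i,j,z,z'}\|Y_i(z)-Y_j(z')\|$ be the range of the potential outcomes. Any known upper bound can replace it.

**Theorem 1.** *For all $n$, $L$, $\mathcal B$ and potential outcomes, and all $\alpha\in(0,1/2]$,*

$$\mathrm{pr}\big\{\|\hat\tau-\tau\|^{1/2}>q_\alpha^{1/2}+C\gamma(B/n)^{1/2}\big\}\le\alpha+\delta .$$

Put $r=\{q_\alpha^{1/2}+C\gamma(B/n)^{1/2}\}^2$. By Theorem 1, $\hat b^{\mathsf T}\hat\tau\pm r$ covers $\hat b^{\mathsf T}\tau$ with probability at least $1-\alpha-\delta$, whatever rule selects $\hat b\in\mathcal B$ from the data. In particular, this covers rescaled inverse regression weights with any number of outcomes and without sample splitting. If $B/(nq_\alpha)\to0$ in probability, then $r/q_\alpha\to1$. For one bounded, nondegenerate outcome, this ratio $B/(nq_\alpha)$ is of order $n^{-1/2}$, so the requirement is a Lindeberg-type condition.

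The leading term of $r$ cannot be reduced. Consider any radius that depends on the observed outcomes but not on the treatment labels, and that has coverage $1-\alpha$ for all potential outcomes. Taking $Y_i(1)=Y_i(0)$ for all $i$ shows that this radius is at least $q_\alpha$ on every data set.

The order of the second term cannot be reduced either. Take the $\ell_1$ norm and $L=n/2$. Let $Y_i(1)$ be the $i$th coordinate vector for $i\le n/2$, and let all other potential outcomes be zero. Then $B=2$, $\|\hat\tau-\tau\|=1/2$ and $q_\alpha=n^{-1}\sum_{i\le n/2}(1+s_i)$. By the hypergeometric central limit theorem, $(n/B)^{1/2}(\|\hat\tau-\tau\|^{1/2}-q_\alpha^{1/2})\to N(0,1/16)$ in distribution. Hence a term of order $o\{(B/n)^{1/2}\}$ would give limiting coverage $1/2$.

## 3. Standardized composite outcomes

### 3.1 Notation: standardized effect size and inverse regression

We now standardize each composite outcome using the data. Let $\hat S=n^{-1}\sum_i(Y_i-\bar Y)(Y_i-\bar Y)^{\mathsf T}$, where $\bar Y=n^{-1}\sum_iY_i$, and define

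$$\|v\|_{\hat S}=\sup_{b\in\mathcal B}\frac{|b^{\mathsf T}v|}{(b^{\mathsf T}\hat Sb)^{1/2}},$$

with $0/0=0$. Let $\hat q_\alpha$ be the corresponding permutation quantile. The statistic $\|\hat\tau\|_{\hat S}^2/4$ is the largest $R^2$ among the regressions of the treatment on $(1,b^{\mathsf T}Y)$. When $\mathcal B=\mathbb R^L$, it is the statistic $\hat\tau^{\mathrm c}$ of Zhang et al. (2025). When $\mathcal B$ consists of the coordinate vectors, it is an increasing function of the largest absolute two-sample $t$-statistic.

Let $\Omega=\frac12\sum_{i,z}\{Y_i(z)-\bar a\}\{Y_i(z)-\bar a\}^{\mathsf T}$, and assume $b^{\mathsf T}\Omega b>0$ for nonzero $b\in\mathcal B$. We measure the influence of a single unit by

$$\omega=\sup_{b\in\mathcal B}\max_{i,z}\frac{|b^{\mathsf T}\{Y_i(z)-\bar a\}|}{(b^{\mathsf T}\Omega b)^{1/2}} .$$

The potential outcomes, $L$ and $\mathcal B$ may all change with $n$.

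### 3.2 Asymptotic theory for a finite set of composite outcomes

**Theorem 2.** *Fix $\alpha\in(0,1/2)$.*

*(i) If $\mathcal B$ has $N$ elements and $\omega\log(2N)\to0$, then*

$$\limsup_{n\to\infty}\mathrm{pr}(\|\hat\tau-\tau\|_{\hat S}>\hat q_\alpha)\le\alpha .$$

*(ii) Let $\mathcal B$ consist of the coordinate vectors. If $n^{-1/2}\log L\to\infty$, then there are potential outcomes with $\tau=0$ and $\omega\le3n^{-1/2}$ for all large $n$, such that*

$$\liminf_{n\to\infty}\mathrm{pr}(\|\hat\tau\|_{\hat S}>\hat q_\alpha)\ge1/2 .$$

For bounded outcomes with variances bounded away from zero, $\omega$ is of order $n^{-1/2}$. Theorem 2 then places the boundary of validity at $\log L\asymp n^{1/2}$. No condition on the correlations or on the heterogeneity of effects appears.

Part (i) gives strong asymptotic control of the familywise error rate for the hypotheses $\tau_\ell=0$ by the single-step procedure of Westfall and Young (1993). It also covers the step-down procedure. Its critical values increase with the set of remaining hypotheses, so a false rejection requires the largest statistic among the true hypotheses to exceed its own permutation quantile (Romano and Wolf, 2005). We can apply part (i) to that subset.

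For binary outcomes, let $m_\ell=\sum_i\{Y_{i\ell}(1)+Y_{i\ell}(0)\}/2\le n/2$ be the expected number of events of type $\ell$. Then $\Omega_{\ell\ell}=m_\ell(1-m_\ell/n)$, so $\omega^2\le2/\min_\ell m_\ell$. Part (i) thus applies whenever $\min_\ell m_\ell/\{\log(2L)\}^2\to\infty$. When $L$ is proportional to $n$, the outcomes may have prevalence almost as low as $(\log n)^2/n$.

### 3.3 Unrestricted inverse regression

When $\mathcal B=\mathbb R^L$, the quantity $\omega^2$ is a maximal leverage score and is at least $L/n$.

**Proposition 3.** *Let $\mathcal B=\mathbb R^L$ and fix $\alpha\in(0,1/2]$.*

*(i) If $\omega^2\log(2L)\to0$, then $\limsup\mathrm{pr}\{\|\hat\tau-\tau\|_{\hat S}>(1+\eta)\hat q_\alpha\}\le\alpha$ for every $\eta>0$.*

*(ii) If $L/n^{2/3}\to\infty$ and $L\le n/2$, then there are binary potential outcomes with $\tau=0$ and $\omega^2\le20L/n$ such that $n\hat\tau^{\mathrm c}\ge L+L^2/(5n)$ with probability tending to one, while the permutation quantile of $n\hat\tau^{\mathrm c}$ is $L+O(L^{1/2})$.*

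In part (ii), both the permutation test and the chi-squared test reject a true null with probability tending to one. If $L/n$ has a positive limit, even a small fixed inflation of the critical value fails. The cause is a correlation between leverage and individual effects, as in the bias of regression adjustment studied by Lei and Ding (2021). Theorems 1 and 2 avoid it because they do not invert $\hat S$.

## 4. Extensions

### 4.1 Stratified experiments and covariate adjustment

Suppose that half of the units are treated in each stratum, independently across strata, and that permutation is within strata. This includes matched pairs. We prove Proposition 2 in this generality, with $a_i$ centred within strata in the definition of $\Delta$. For every $\alpha\in(0,1)$, it gives

$$\mathrm{pr}(\|\hat\tau-\tau\|>q_\alpha+C\gamma\Delta/n)\le\alpha+\delta .\tag{2}$$

All the results also apply after we subtract a prespecified function of the covariates from the outcomes, since this leaves $\tau$ unchanged.

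### 4.2 Inverse regression by machine learning

Let $\mathcal F$ be any prespecified class of functions of the outcomes with values in $[0,1]$. Let $\tau(f)$ be the average effect on $f(Y)$, with estimator $\hat\tau(f)$. Encode each potential outcome as an indicator vector over the at most $2n$ values that occur. Then $\sup_{f\in\mathcal F}|\hat\tau(f)-\tau(f)|$ is of the form $\|\hat\tau-\tau\|$ with $B\le1$. Theorem 1 therefore gives a confidence interval for the effect on a classifier trained on all of the data. The class need not be Donsker or even Glivenko–Cantelli.

### 4.3 Limitations

Equal arms are essential for the unstudentized test, which otherwise fails even with one outcome (Romano, 1990; Ding, 2017). Our statistics are two-sided. Our estimand is the sample average effect, whereas Zhang et al. (2025) consider a superpopulation. We have not optimized the constant in Theorem 1 or its dependence on $\delta$.

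---

# Supplementary Material

Section S1 collects lemmas. Sections S2 and S3 prove the results in Sections 2 and 3.

**Notation.** We work with

$$X=\sum_is_ia_i=n(\hat\tau-\tau)/2,\qquad X^*=\sum_is_i^*Y_i=n\hat\tau^*/2,$$

and rescale sets and quantiles accordingly. Subtracting a constant from all potential outcomes in a stratum changes neither vector. Except in the two counterexamples, we therefore take the $a_i$ to be centred. Under complete randomization, $\|a_i\|$, $\|d_i\|$ and $\|Y_i\|$ are then at most $B$. The standard normal distribution function is $\Phi$.

Call $F$ a *convex contraction* if it is convex and $|F(v)-F(w)|\le\|v-w\|$. Its subgradients lie in the convex hull of $\mathcal B\cup-\mathcal B$. The distance to a convex set is an example. Define

$$\kappa(v)=\sup E\Big\|\sum_jc_j\epsilon_jv_j\Big\| .$$

The supremum is over filtrations to which the signs are adapted, with each $\epsilon_j$ independent of the past, and over predictable $c_j$ with $E\sum_jc_j^2\le1$.

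## S1. Some useful lemmas

**Lemma S1.** *(i) Consider a completely randomized or stratified experiment with equal arms. If $f:\mathbb R^n\to\mathbb R$ is convex and $K$-Lipschitz in the Euclidean norm, then $\mathrm{pr}\{|f(s)-Ef(s)|>x\}\le2\exp(-cx^2/K^2)$.*

*(ii) Under complete randomization, if $\sum_ic_i=0$ and $\varsigma^2=n\sum_ic_i^2/(n-1)>0$, then $\sup_x|\mathrm{pr}(\sum_is_ic_i\le x\varsigma)-\Phi(x)|\le C\max_i|c_i|/\varsigma$.*

Part (i) is the standard consequence of the convex distance inequality for a random permutation (Talagrand, 1995, Theorem 5.1), which McDiarmid (2002) extended to independent permutations; see Adamczak et al. (2016, Theorem 3.1) for the derivation. Part (ii) is a special case of the theorem of Bolthausen (1984).

**Lemma S2.** *(i) We have $\kappa(v)+\{M(v)\sigma(v)\}^{1/2}\le\Delta(v)$.*

*(ii) If $v'$ lists the differences of $v$ within disjoint pairs of indices, then $W(v')\le2W(v)$ and $\Delta(v')\le2\Delta(v)$. Moreover, $E\|\sum_is_iv_i\|\le2W(v)$.*

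*Proof.* (i) Omit the argument $v$, and split the $c_j$ at a level $\theta>0$. The terms with $|c_j|>\theta$ contribute at most $M\,E\sum_jc_j^2/\theta\le M/\theta$.

For the other terms, use auxiliary randomization to write $c_j1(|c_j|\le\theta)/\theta$ as the conditional mean of a sign $e_j$ that is determined before $\epsilon_j$. The products $e_j\epsilon_j$ are independent fair signs, so Jensen's inequality bounds this contribution by $\theta W$. Optimizing over $\theta$ gives $\kappa\le2(MW)^{1/2}$. Khintchine's inequality gives $\sigma\le3^{1/2}W$, and the general bound follows.

If $\mathcal B$ has $N$ elements, then each of the $2N$ variables $\exp(\pm\lambda\sum_jc_j\epsilon_jb^{\mathsf T}v_j-\lambda^2M^2\sum_jc_j^2/2)$ has mean at most one. Jensen's inequality gives $\kappa\le\lambda^{-1}\log(2N)+\lambda M^2/2$, so $\kappa\le M\{2\log(2N)\}^{1/2}$.

(ii) The triangle inequality and Jensen's inequality give $W(v')\le2W(v)$. Passing to differences also at most doubles $M$ and $\sigma$. Finally, we can generate $s$ by pairing the units at random within strata and treating one random unit in each pair. ∎

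**Lemma S3.** *Assume complete randomization and $\sum_iv_i=0$. Let $S=\sum_i\epsilon_iv_i$ and $S'=\sum_is_iv_i$. Then $E\|S\|\le2E\|S'\|$. Moreover, there is a coupling under which every convex contraction $F$ satisfies*

$$E|F(S)-F(S')|\le n^{-1/2}\big\{(E\|S\|^2)^{1/2}+(E\|S'\|^2)^{1/2}\big\}+4n^{-1/4}\sigma(v).$$

*Proof.* Let $D=|\sum_i\epsilon_i|/2$, and let $e$ be the majority sign, with $e=1$ in case of a tie. Obtain $s$ by flipping a uniformly chosen $D$-subset $I$ of $\{i:\epsilon_i=e\}$. By exchangeability, $s$ is uniform, and given $(s,D,e)$ the set $I$ is a uniform $D$-subset of $\{i:s_i=-e\}$.

We have $S-S'=2e\sum_{i\in I}v_i$ and $\sum_{\epsilon_i=e}v_i=eS/2$. Hence $E(S'\mid\epsilon)=nS/(n+2D)$. Since $2D\le n$, Jensen's inequality gives the first claim.

If $u$ is a subgradient of $F$ at $S$, then $F(S)-F(S')\le2|\sum_{i\in I}u^{\mathsf T}v_i|$. Given $\epsilon$, this sum has mean at most $D\|S\|/n$ in absolute value and variance at most $2D\sigma(v)^2/n$. Since $ED^2=n/4$, we obtain

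$$E\{F(S)-F(S')\}_+\le n^{-1/2}(E\|S\|^2)^{1/2}+2n^{-1/4}\sigma(v).$$

Taking a subgradient at $S'$ and conditioning on $(s,D,e)$ bounds the negative part in the same way. ∎

The next lemma is an anti-concentration bound in the spirit of the Littlewood–Offord theorem for polytopes of O'Donnell et al. (2018).

**Lemma S4.** *Let $S=\sum_i\epsilon_iv_i$, where $|v_{i\ell}|\le w$ and $\sum_iv_{i\ell}^2\ge1/2$ for all $i$ and $\ell$. For any thresholds $t_\ell$, the variable $F=\max_\ell(|S_\ell|-t_\ell)$ satisfies $\mathrm{pr}(|F|\le w)\le128\,w\,E\|S\|_\infty$.*

*Proof.* Put $\rho=64w^2$. Since $E\|S\|_\infty\ge6^{-1/2}$, we may assume $\rho\le1/2$. Flip each sign independently with probability $\rho$, and let $F'$ be the new value of $F$. It has the same law as $F$.

Evaluating the maximum at the original maximizing coordinate gives $F'\ge F-2\rho\|S\|_\infty+U$. Given $\epsilon$, the variable $U$ is a sum of independent centred terms bounded by $2w$, with total variance $V\ge2\rho(1-\rho)\ge64w^2$. Its conditional fourth moment is at most $3V^2+4w^2V\le4V^2$. Hölder's inequality then gives $E(U_+\mid\epsilon)\ge V^{1/2}/4\ge2w$.

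The quantity $E\{(F+U)_+\mid\epsilon\}-F_+$ is nonnegative by Jensen's inequality. It is also at least $E(U_+\mid\epsilon)-|F|$. Therefore,

$$0=EF'_+-EF_+\ge w\,\mathrm{pr}(|F|\le w)-2\rho E\|S\|_\infty .\qquad∎$$

## S2. Proofs of the results in Section 2

### S2.1 Proof of Proposition 1

Omit the argument $v$. We may assume that $M>0$ and that $p_k=\mathrm{pr}(S\in A_k)>0$ for $k=0,1$. Put $H=-\frac12\log(p_0p_1)$ and $S(e)=\sum_je_jv_j$. Let $\nu_k$ be uniform on $\{e\in\{-1,1\}^m:S(e)\in A_k\}$, and let $F$ be the distance to $A_0/2+A_1/2$. We use the entropy inequality $E_Pf\le\mathrm{KL}(P,Q)+\log E_Qe^f$.

*Step 1: the coupling.* We generate sign vectors $\xi^0$, $\xi^1$ and $\zeta$ one coordinate at a time. Let $\mu_j^k$ be the mean of the $j$th coordinate under $\nu_k$, given that the earlier coordinates equal $\xi_1^k,\ldots,\xi_{j-1}^k$. Set it to zero if this event is $\nu_k$-null. Put

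$$\mu_j=(\mu_j^0+\mu_j^1)/2,\qquad g_j=|\mu_j^0-\mu_j^1|/2,$$

so that $|\mu_j|+g_j\le1$.

Draw a sign $\zeta_j$ with mean $\mu_j$. Then draw $I_j\in\{0,1\}$ with mean $\pi_j=g_j/(1+\mu_j\zeta_j)$, where $0/0=0$. If $I_j=0$, set $\xi_j^0=\xi_j^1=\zeta_j$. If $I_j=1$, set $\xi_j^0=-\xi_j^1=\mathrm{sign}(\mu_j^0-\mu_j^1)$.

Given the past, $I_j$ and $\pi_j$ have mean $g_j$, and $\zeta_jI_j$ has mean zero. Thus $\xi_j^k$ has conditional mean $\mu_j^k$, and $\xi^k$ has law $\nu_k$.

Let $P$ be the law of $(\zeta,I)$. Let $Q$ be its law when each $\zeta_j$ is instead a fair sign and all other rules are unchanged. Expectations are under $P$ unless indicated. The relative entropy $\phi(\mu)$ of a sign with mean $\mu$ with respect to a fair sign is convex and at least $\mu^2/2$. The chain rule gives $E\sum_j\phi(\mu_j^k)=-\log p_k$. Consequently,

$$\mathrm{KL}(P,Q)=E\sum_j\phi(\mu_j)\le H,\qquad E\sum_j(\mu_j^2+g_j^2)\le2H,\qquad E\sum_j|\mu_j|\pi_j=E\sum_j|\mu_j|g_j\le H.\tag{S1}$$

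*Step 2: the distance to the arithmetic midpoint.* Let $u$ be a subgradient of $F$ at $S(\zeta)$, chosen as a function of $\zeta$ alone, and put $c_j=u^{\mathsf T}v_j$. Then $|c_j|\le M$ and $\sum_jc_j^2\le\sigma^2$. The function $F$ vanishes at $\{S(\xi^0)+S(\xi^1)\}/2$. Also, $\zeta_j-(\xi_j^0+\xi_j^1)/2=\zeta_jI_j$ and $\zeta_j\pi_j=\zeta_jg_j-\mu_j\pi_j$. Therefore,

$$F\{S(\zeta)\}\le\sum_jc_j\zeta_jI_j\le\underbrace{\sum_jc_j\zeta_j(I_j-\pi_j)}_{T_1}+\underbrace{\Big\|\sum_jg_j\zeta_jv_j\Big\|}_{T_2}+M\sum_j|\mu_j|\pi_j .$$

By (S1), the last term has mean at most $MH$.

For $T_2$, couple $\zeta_j$ with a fair sign $\epsilon_j$ that is independent of the past and differs from $\zeta_j$ with conditional probability $|\mu_j|/2$. The $g_j$ are predictable, so (S1) gives

$$ET_2\le E\Big\|\sum_jg_j\epsilon_jv_j\Big\|+M\,E\sum_j|\mu_j|g_j\le\kappa(2H)^{1/2}+MH .$$

For $T_1$, the difficulty is that $c_j$ depends on all of $\zeta$. Under $Q$, however, the joint mass function is $2^{-m}\prod_j\pi_j^{I_j}(1-\pi_j)^{1-I_j}$. Hence, given the entire vector $\zeta$ and $I_1,\ldots,I_{j-1}$, the variable $I_j$ is still Bernoulli with mean $\pi_j$.

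Take $\lambda=(M\sigma)^{-1/2}$, which is at most $1/M$ because $\sigma\ge M$. Since $e^y\le1+y+y^2$ for $|y|\le1$, successive conditioning gives

$$E_Q\exp\Big(\lambda T_1-\lambda^2\sum_jc_j^2\pi_j\Big)\le1 .$$

The entropy inequality yields $ET_1\le H/\lambda+\lambda E\sum_jc_j^2\pi_j$. We have $\pi_j\le g_j+|\mu_j|\pi_j$ and $\sum_jc_j^4\le M^2\sigma^2$. By the Cauchy–Schwarz inequality and (S1), $E\sum_jc_j^2\pi_j\le M\sigma(2H)^{1/2}+M^2H$. Thus

$$ET_1\le(M\sigma)^{1/2}\{2H+(2H)^{1/2}\}.$$

Adding the three bounds and applying Lemma S2(i), we obtain

$$EF\{S(\zeta)\}\le\Delta(v)\{(2H)^{1/2}+4H\}.$$

*Step 3: conclusion.* Under $Q$, the vector $\zeta$ is uniform. Apply the entropy inequality to $-F\{S(\zeta)\}/w$ with $w>0$. Since $e^{-H}\{(2H)^{1/2}+4H\}\le3$, the sum $S$ with fair signs satisfies

$$Ee^{-F(S)/w}\ge\exp\big[-H-\Delta(v)\{(2H)^{1/2}+4H\}/w\big]\ge(p_0p_1)^{1/2}-3\Delta(v)/w .$$

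The left-hand side is at most $\mathrm{pr}\{F(S)\le x\}+e^{-x/w}$. Taking $w=6\Delta(v)/\delta$ and $x=w\log(2/\delta)$ completes the proof. ∎

### S2.2 Proof of Proposition 2 and of (2)

We allow strata and assume $\Delta>0$, the other case being trivial. On the present scale, $x=C\gamma\Delta$.

(i) Let $z_i=s_is_i^*$. In each stratum, equally many units have $(s_i,s_i^*)=(1,1)$ and $(-1,-1)$. Likewise, equally many have $(1,-1)$ and $(-1,1)$. Match the first two groups by a uniform bijection, and do the same for the last two. Call the resulting pairing $\Pi$.

The number of possible pairings depends on $(s,s^*)$ only through $z$. The pairs $(s,s^*)$ compatible with a given $(\Pi,z)$ are exactly those in which $s^*$ has opposite signs within each pair and $s_i=z_is_i^*$. They are therefore equally likely.

Hence, given $(\Pi,z)$, the vector $X'=\sum_is_i^*a_i$ is a sum of the within-pair differences of the $a_i$ with independent fair signs. By (1), $X^*=X'+R$, where $R=\sum_iz_id_i$ is now a constant.

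By symmetry, $A-R$ and $A+R$ have the same conditional probability under the law of $X'$, and their Minkowski average is $A$. Proposition 1 and Lemma S2(ii) give

$$\mathrm{pr}(X^*\in A\mid\Pi,z)\le\mathrm{pr}(X'\in A^x\mid\Pi,z)+\delta .$$

Taking expectations proves (i), because $X'$ has the law of $X$.

(ii) Let $F$ be the distance to $A$. Both $F$ and $(F-x)_+$ are convex contractions. For a convex contraction $G$, the map

$$s\mapsto E^*G\Big\{\sum_is_i^*(a_i+s_id_i)\Big\}$$

is convex on $\mathbb R^n$. By Lemma S2, its Lipschitz constant is at most $\sup_{\|h\|_2=1}E\|\sum_is_i^*h_id_i\|\le2\kappa(d)\le2\Delta$.

By Lemma S1(i), if the constant in $x$ is large enough, then with probability at least $1-\delta$ both $E^*F(X^*)$ and $E^*\{F(X^*)-x\}_+$ lie within $x\delta/2$ of their means. The function

$$\varphi=(1-F/x)_+=1-F/x+(F-x)_+/x$$

lies between the indicators of $A$ and $A^x$. On the event above,

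$$\mathrm{pr}^*(X^*\in A)\le E^*\varphi(X^*)\le E\varphi(X^*)+\delta\le\mathrm{pr}(X^*\in A^x)+\delta .$$

This proves (ii).

To prove (2), we may assume $\alpha+2\delta<1$. Let $t_0$ be the smallest $t$ with $\mathrm{pr}(\|X\|\le t)\ge1-\alpha-2\delta$. Apply (ii) and then (i) to the ball of radius $t<t_0-2x$. With probability at least $1-\delta$,

$$\mathrm{pr}^*(\|X^*\|\le t)\le\mathrm{pr}(\|X\|\le t+2x)+2\delta<1-\alpha .$$

Letting $t$ increase to $t_0-2x$ shows that $\mathrm{pr}(q_\alpha<t_0-2x)\le\delta$. Thus $\mathrm{pr}(\|X\|>q_\alpha+2x)\le\alpha+3\delta$. Replacing $\delta$ by $\delta/3$ changes only the constant. ∎

### S2.3 Proof of Theorem 1

We bound $\Delta$ in terms of $q_\alpha$. Let $\hat W=W(Y_1,\ldots,Y_n)$ and $\bar W=E\hat W\le nB$. Since $s$ and $-s$ have the same law, the triangle inequality gives $W(a)\le\bar W$ and $W(d)\le\bar W$. Hence $\Delta\le8(B\bar W)^{1/2}$.

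As a function of $s$, $\hat W$ is convex and $\kappa(d)$-Lipschitz. By Lemma S1(i), with probability at least $1-\delta$,

$$\bar W\le\hat W+C(B\bar W)^{1/2}/\delta .\tag{S2}$$

Put $y_i=Y_i-\bar Y$, so that $X^*=\sum_is_i^*y_i$. Lemma S3 gives $\hat W\le2E^*\|X^*\|+n^{1/2}\|\bar Y\|$. Since $n\bar Y=\sum_is_id_i$, Lemma S2(ii) gives

$$E(n^{1/2}\|\bar Y\|)\le2n^{-1/2}\bar W\le2(B\bar W)^{1/2}.$$

By Markov's inequality, with probability at least $1-\delta$,

$$\hat W\le2E^*\|X^*\|+2(B\bar W)^{1/2}/\delta .\tag{S3}$$

Next, $\|X^*\|$ is convex and $\sigma(y)$-Lipschitz in $s^*$, and $\mathrm{pr}^*(\|X^*\|\le q_\alpha)\ge1/2$. Lemma S1(i) implies $E^*\|X^*\|\le q_\alpha+C\sigma(y)$. If $\sigma(y)>0$, apply Lemma S1(ii) to a weight $b$ attaining $\sigma(y)$ to obtain

$$1/2\le\mathrm{pr}^*(|b^{\mathsf T}X^*|\le q_\alpha)\le C(q_\alpha+B)/\sigma(y).$$

Thus $E^*\|X^*\|\le C(q_\alpha+B)$ for every $s$.

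Combining this bound with (S2) and (S3) gives $\bar W\le C(q_\alpha+B)+C(B\bar W)^{1/2}/\delta$, and therefore $\bar W\le C(q_\alpha+B/\delta^2)$. By (2), with probability at least $1-\alpha-3\delta$,

$$\|X\|\le q_\alpha+C\gamma(Bq_\alpha)^{1/2}+C\gamma^2B\le(q_\alpha^{1/2}+C'\gamma B^{1/2})^2 .$$

Rescaling and replacing $\delta$ by $\delta/3$ completes the proof. ∎

## S3. Proofs of the results in Section 3

### S3.1 Proof of Theorem 2(i)

Treat the $N$ composites as the outcomes, and scale them so that $\sum_i(a_{i\ell}^2+d_{i\ell}^2)=1$ for every $\ell$. Then $|a_{i\ell}|\le\omega$, $|d_{i\ell}|\le\omega$ and $n\omega^2\ge1$. Define

$$\Lambda=\log(2N),\qquad\theta_\ell^2=\sum_id_{i\ell}^2,\qquad\hat\sigma_\ell^2=\sum_i(Y_{i\ell}-\bar Y_\ell)^2,\qquad\eta=(\omega\Lambda)^{1/2}\to0 .$$

Up to a common factor, the statistic is $T=\max_\ell|X_\ell|/\hat\sigma_\ell$. Let $q$ be its permutation quantile on this scale. Absolute values and inequalities between vectors are coordinatewise.

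We use the maximum norm, for which

$$\Delta\le C(\omega\Lambda^{1/2}+\omega^{1/2})=o(\Lambda^{-1/2}).$$

Let $S=\sum_i\epsilon_ia_i$. The coordinates of $S$ and $X$ are sub-Gaussian, so $E\|S\|_\infty^2+E\|X\|_\infty^2\le C\Lambda$. Under the coupling of Lemma S3, uniformly over convex contractions,

$$E|F(X)-F(S)|\le C\{(\Lambda/n)^{1/2}+n^{-1/4}\}=o(\Lambda^{-1/2}).\tag{S4}$$

*Step 1: the standardization.* Let $K=\eta^{-1/2}\to\infty$. Lemma S1(i) and a union bound show that, with probability tending to one,

$$\Big|\sum_is_ia_{i\ell}d_{i\ell}\Big|\le K\omega\theta_\ell\Lambda^{1/2},\qquad\Big|\sum_is_id_{i\ell}\Big|\le K\theta_\ell\Lambda^{1/2}\qquad\text{for all }\ell.\tag{S5}$$

We have $\hat\sigma_\ell^2=1+2\sum_is_ia_{i\ell}d_{i\ell}-n^{-1}(\sum_is_id_{i\ell})^2$. For large $n$, (S5) therefore implies $|\hat\sigma_\ell-1|\le3K\omega\theta_\ell\Lambda^{1/2}=o(1)$.

Fix $\alpha'\in(\alpha,1)$. Let $t_0$ be the smallest scalar with $\mathrm{pr}(|X|\le t_0-\eta\theta)\ge1-\alpha'$. Then $0\le t_0=O(\Lambda^{1/2})$. Since $K\omega\Lambda=\eta^{3/2}$, for large $n$ the event (S5) implies

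$$t_0-\eta\theta_\ell\le t_0\hat\sigma_\ell\le t_0+\eta\theta_\ell\qquad\text{for all }\ell .$$

In particular, $\mathrm{pr}(T>t_0)\le\alpha'+o(1)$. As $\alpha'$ is arbitrary, it suffices to show that $\mathrm{pr}(q<t_0)\to0$.

Suppose that this fails, and pass to a subsequence along which $\mathrm{pr}(q<t_0)$ is bounded away from zero. The event $\mathrm{pr}^*(|X^*|\le t_0+\eta\theta)\ge1-\alpha$ then also has probability bounded away from zero. Let $\delta\to0$ so slowly that $x=C\gamma\Delta=o(\Lambda^{-1/2})$, and define the vector $t=t_0+\eta\theta+x$. Parts (ii) and (i) of Proposition 2 give, in turn,

$$\mathrm{pr}(|X^*|\le t)\ge1-\alpha-o(1),\qquad\mathrm{pr}(|X|\le t+x)\ge1-\alpha-o(1).\tag{S6}$$

Put $\tilde\theta_\ell=\theta_\ell+\Lambda^{-1/2}$. By Helly's theorem, along a further subsequence, $\mathrm{pr}(|X|\le t-u\tilde\theta)$ converges to a nonincreasing function $\psi(u)$ at its continuity points. Apply (S4) to $F(v)=\max_\ell(|v_\ell|-t_\ell+u\tilde\theta_\ell)$. Since $\tilde\theta_\ell\ge\Lambda^{-1/2}$, it shows that $\mathrm{pr}(|S|\le t-u\tilde\theta)$ has the same limit at these points. By (S6), $\psi(0-)\ge1-\alpha$.

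*Step 2: $\psi(0+)>0$.* Let $J=\{\ell:\theta_\ell\le\Lambda^{-1/2}/2\}$. For $\ell\in J$, we have $\sum_ia_{i\ell}^2\ge1/2$ and $\tilde\theta_\ell\le3\Lambda^{-1/2}/2$. For $\ell\notin J$, we have $\tilde\theta_\ell\le3\theta_\ell$ and $\omega/\theta_\ell\le2\omega\Lambda^{1/2}\to0$.

Fix $u>0$. If $|X|\le t-u\tilde\theta$ fails, then one of the following events occurs:

$$\mathcal E_1=\big\{|X_\ell|>t_\ell-3u\theta_\ell1(\ell\notin J)\text{ for some }\ell\big\},\qquad\mathcal E_2=\Big\{-\tfrac32u\Lambda^{-1/2}<\max_{\ell\in J}(|X_\ell|-t_\ell)\le0\Big\}.$$

By (S4) and Lemma S4 with $w=2u\Lambda^{-1/2}$, we have $\mathrm{pr}(\mathcal E_2)\le Cu+o(1)$.

For $\mathcal E_1$, write $X^*=X'+R$ as in Section S2.2, where $X'$ is a function of $s^*$ with the law of $X$. Given $s^*$, the variable $R_\ell=\sum_is_is_i^*d_{i\ell}$ is symmetric, with variance

$$\frac n{n-1}\Big\{\theta_\ell^2-n^{-1}\Big(\sum_is_i^*d_{i\ell}\Big)^2\Big\}.$$

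When $s^*$ satisfies (S5), this equals $\theta_\ell^2\{1+o(1)\}$ uniformly in $\ell$. Use symmetry for $\ell\in J$ and Lemma S1(ii) for $\ell\notin J$. For either sign and uniformly in $\ell$,

$$\mathrm{pr}\{\pm R_\ell\ge3u\theta_\ell1(\ell\notin J)\mid s^*\}\ge\Phi(-3u)-o(1).$$

When $X'$ satisfies the condition in $\mathcal E_1$, apply this bound to a violating coordinate, with the sign of $X'_\ell$. The probability that $|X^*|\le t$ fails is therefore at least $\Phi(-3u)\,\mathrm{pr}(\mathcal E_1)-o(1)$. By (S6), at continuity points,

$$\psi(u)\ge1-\alpha/\Phi(-3u)-Cu .$$

This is positive for small $u$, because $\alpha<1/2$.

*Step 3: $\psi(0+)\ge\psi(0-)$.* Apply Proposition 1 to $S$ and the boxes $\{v:|v|\le t-u_k\tilde\theta\}$, $k=0,1$. Its enlargement is $o(\Lambda^{-1/2})$. For continuity points $u_0<0<u_1$ and $u<(u_0+u_1)/2$, it gives $\psi(u_0)\psi(u_1)\le\psi(u)^2$.

When $u_0$ is close to zero, we may take $u>0$. Hence $\psi(0-)\psi(u_1)\le\psi(0+)^2$. Letting $u_1$ decrease to zero and using Step 2 proves the claim.

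It follows that $\psi(u)>1-\alpha'$ at some continuity point $u>0$. For large $n$,

$$t-u\tilde\theta\le(t_0-u\Lambda^{-1/2}/2)-\eta\theta .$$

This contradicts the minimality of $t_0$. ∎

### S3.2 Proof of Theorem 2(ii)

Let $L_0=2^{\lfloor n^{1/2}\rfloor}$. Choose $k$ with $k/n^{1/2}\to\infty$, $k\le n^{3/4}$ and $2^kL_0\le L$, and put $m=n-k$. Index the outcomes by $(e,j)\in\{-1,1\}^k\times\{1,\ldots,L_0\}$, duplicating some to reach $L$. Let $\xi_{ij}$ be independent fair signs. For outcome $(e,j)$, set

$$a_i=d_i=e_i\quad(i\le k),\qquad a_i=\xi_{ij},\quad d_i=-m^{-1}\sum_{h\le k}e_h\quad(i>k).$$

Then $\tau=0$, and all potential outcomes lie in $[-2,2]$ for large $n$. Probabilities below include the randomness of $\xi$.

For a sign vector $v$, let $G(v)=\max_j|\sum_{i>k}v_i\xi_{ij}|$. Its law does not depend on $v$. We first show that

$$G(v)=g+O_p(n^{1/4})\quad\text{for a deterministic }g\asymp n^{3/4}.\tag{S7}$$

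Let $U$ be a sum of $m$ fair signs, and let $p(y)=\mathrm{pr}(|U|\ge y)$. Let $g$ be the largest support point with $L_0p(g)\ge1$. The standard upper and lower bounds on binomial tails give $g\asymp(m\log L_0)^{1/2}\asymp n^{3/4}$.

At positive support points,

$$\frac{\mathrm{pr}(U=y+2)}{\mathrm{pr}(U=y)}=\frac{m-y}{m+y+2}\le e^{-y/m},$$

so $p(y+2)\le e^{-y/m}p(y)$. For integers $0\le h\le g/4$, it follows that

$$\mathrm{pr}(G\ge g+2+2h)\le e^{-hg/m},\qquad\mathrm{pr}(G<g-2h)\le\exp\{-e^{hg/(2m)}\}.$$

Since $m/g\asymp n^{1/4}$, this proves (S7).

Let $k_1$ be the number of treated units among the first $k$, and put $V=m+4k_1\asymp n$. For $i>k$, we have $|d_i|\le k/m$. Uniformly over the outcomes, (S7) therefore gives $\sum_iY_i^2=V+O_p(n^{1/2})$ and $|\sum_iY_i|\le3k+G(1,\ldots,1)=O_p(n^{3/4})$. Thus

$$\sum_i(Y_i-\bar Y)^2=V\{1+O_p(n^{-1/2})\}$$

uniformly over the outcomes. Maximizing over $(e,j)$ gives

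$$\|X\|_\infty=k+G(s),\qquad\|X^*\|_\infty\le2k_1+G(s^*)+\frac km\Big|\sum_{i>k}s_is_i^*\Big| .$$

The last term is $O_p(kn^{-1/2})=O_p(n^{1/4})$. Let $T$ and $T^*$ be the observed and permuted standardized statistics, scaled as in Section S3.1. Then

$$V^{1/2}(T-T^*)\ge k-2k_1-O_p(n^{1/4}).$$

Now $(k-2k_1)/k^{1/2}\to N(0,1)$ in distribution, and $n^{1/4}=o(k^{1/2})$. For each $\eta>0$, it follows that $\mathrm{pr}(T^*\ge T,\ k-2k_1\ge\eta k^{1/2})\to0$. By Markov's inequality, the permutation $p$-value tends to zero in probability on the event $k-2k_1\ge\eta k^{1/2}$. The lower limit of the rejection probability is thus at least $\Phi(-\eta)$ for every $\eta>0$, and hence at least $1/2$.

Finally, $\|\bar a\|_\infty=o_p(1)$ and $\min_\ell\Omega_{\ell\ell}\ge n\{1-o_p(1)\}$, so $\omega\le3n^{-1/2}$ with probability tending to one. Some realization of $\xi$ therefore has both required properties. ∎

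### S3.3 Proof of Proposition 3

(i) By affine invariance, assume $\Omega=I$. Then $\|Y_i(z)\|_2\le\omega$ and $L\le n\omega^2$. We have

$$n\hat S-I=\sum_is_iA_i-n\bar Y\bar Y^{\mathsf T},\qquad A_i=\{Y_i(1)Y_i(1)^{\mathsf T}-Y_i(0)Y_i(0)^{\mathsf T}\}/2,$$

and $\sum_iA_i^2\preceq\omega^2I$. For symmetric matrices of order $L$, Tropp (2015, Theorem 4.1.1) gives

$$E\Big\|\sum_i\epsilon_iA_i\Big\|_{\mathrm{op}}\le\Big\{2\log(2L)\Big\|\sum_iA_i^2\Big\|_{\mathrm{op}}\Big\}^{1/2}.$$

Together with Lemma S2(ii), this shows that $\sum_is_iA_i\to0$ in probability in operator norm. Also, $E(n\|\bar Y\|_2^2)\le2L/n\to0$. Hence the ratio of $\|\cdot\|_{\hat S}$ to $n^{1/2}\|\cdot\|_2$ tends to one in probability, uniformly over vectors. The same then holds for their permutation quantiles.

For the Euclidean norm, $B\le2\omega\to0$. Applying Lemma S1(ii) to one coordinate shows that the permutation quantile of $\|X^*\|_2$ is bounded away from zero with probability tending to one. Theorem 1 with arbitrarily small $\delta$ gives the result.

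(ii) Let $k=\lfloor n/(2L)\rfloor$ and $m=k(L-1)$. Choose disjoint groups $G_1,\ldots,G_{L-1}$ of $k$ units each. Let $G$ be their union and $G_0$ its complement, and choose $G'\subset G_0$ of size $m$. For $\ell<L$, let both potential outcomes be the indicator of $G_\ell$. Let the last outcome be the indicator of $G$ under treatment and of $G'$ under control. Then $\tau=0$.

In the regression on an intercept and the $2n$ potential outcome vectors, each leverage is at most $1/(2k)+2/m$. This is because each group has at least $2k$ rows, and the last outcome has residual sum of squares at least $m/2$ given the groups. Thus $\omega^2\le5/k\le20L/n$.

We have $n\hat\tau^{\mathrm c}=\|Hs\|_2^2$, where $H$ projects onto the span of the intercept and the observed outcomes. If $P$ is a fixed projection of rank $h+1$ whose range contains the intercept, then $E\|Ps\|_2^2=nh/(n-1)$. By Lemma S1(i), $\|Ps\|_2=h^{1/2}+O_p(1)$ uniformly in $P$. Given $s$, the projection $H$ is fixed and has rank $L$ or $L+1$. The permutation quantile is therefore $L+O(L^{1/2})$.

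Now let $P$ project onto the indicators of $G_0,\ldots,G_{L-1}$, so that $\|Ps\|_2^2=L+O_p(L^{1/2})$. Let $y\in\{0,1\}^n$ be the last observed outcome. Its entries are $a_{iL}+s_id_{iL}$, where $a_{\cdot L}=(1_G+1_{G'})/2$ and $d_{\cdot L}=(1_G-1_{G'})/2$.

The term $s^{\mathsf T}(I-P)a_{\cdot L}$ is $O_p(n^{1/2})$, and $\sum_id_{iL}=0$. Let $\bar s_\ell$ be the mean of $s$ on $G_\ell$. Since $\bar s_0=O_p(n^{-1/2})$,

$$\sum_i(Ps)_is_id_{iL}=\frac12\sum_{\ell\ge1}k\bar s_\ell^2-\frac12\bar s_0\sum_{i\in G'}s_i=\frac12\|Ps\|_2^2+O_p(1).$$

It follows that $s^{\mathsf T}(I-P)y=-L/2+O_p(n^{1/2})$. Because $\|(I-P)y\|_2^2\le n$,

$$\|Hs\|_2^2\ge\|Ps\|_2^2+n^{-1}\{s^{\mathsf T}(I-P)y\}^2=L+O_p(L^{1/2})+\frac{L^2}{4n}\{1+o_p(1)\}.$$

The condition $L/n^{2/3}\to\infty$ makes $L^{1/2}$ negligible relative to $L^2/n$, which completes the proof. ∎
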